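\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ch}{ch}
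\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Unitary vertex algebras and complex Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the coset construction yields unitary vertex algebras on a line of complex levels. If $U$ is a unitary vertex operator superalgebra containing the affine vertex algebra $V_k(\g)$, then the diagonal coset of $V^{\kappa-h^\vee}(\g)\otimes U$ is unitary for every non-real $\kappa$ with $\re\kappa=-k/2$. Unitary representations of the complex Lie group of $\g$ give unitary modules over these cosets. Both statements follow from a no-ghost theorem valid for all real semisimple Lie algebras. Next, for $\g$ simply laced, we classify the irreducible unitary modules over the principal $W$-algebra for $\rank\g<c<\rank\g+48\|\rho\|^2$. They correspond, independently of $c$, to irreducible unitary representations of complex reductive groups, and the correspondence preserves signatures of invariant forms.
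\end{abstract}

\maketitle

\section{Introduction}

Our main result is that the coset construction of Goddard, Kent and Olive \cite{GKO} produces unitary vertex algebras along a whole line of non-real levels. Let $\g$ be a simple Lie algebra with dual Coxeter number $h^\vee$, and let $V^k(\g)$ and $V_k(\g)$ be its universal and simple affine vertex algebras. Vertex algebras may have an odd part, and ``unitary'' always refers to a positive definite form.

\begin{theorem}\label{A}
Let $U$ be a unitary conformal vertex algebra of central charge $c_U$ which contains $V_k(\g)$, $k\ge1$, as a unitary subalgebra. Let $\kappa\in\C\setminus\R$ satisfy $\re\kappa=-k/2$. Then the diagonal coset
\[
\cC_\kappa(U)=\Com\bigl(V^{\kappa+k-h^\vee}(\g),\,V^{\kappa-h^\vee}(\g)\otimes U\bigr)
\]
is simple and unitary. It has the graded dimension of $U^\g$, and its central charge is
\begin{equation}\label{cc}
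c=c_U+\frac{k\,h^\vee\dim\g}{|\kappa|^2}.
\end{equation}
\end{theorem}

So every such orbifold $U^\g$ comes with a family of unitary vertex algebras, whose central charges fill the interval $(c_U,\,c_U+4h^\vee\dim\g/k)$. The ambient algebra $V^{\kappa-h^\vee}(\g)\otimes U$ has non-real central charge, so even the conjugate linear involution of $\cC_\kappa(U)$ has to be constructed.

Let $\g$ be simply laced of rank $\ell$ and take $U=V_1(\g)$. By \cite{ACL}, $\cC_\kappa(U)$ is then the principal $W$-algebra of $\g$, and the interval is
\begin{equation}\label{range}
\ell<c<m_0:=\ell+48\|\rho\|^2 .
\end{equation}
Unitarity in this range was proved for $sl_3$ by Carpi, Tanimoto and Weiner \cite{CTW}, and in general by Kac, M\"oseneder Frajria and Papi \cite[Thm.~1.2]{KMP}, by means of free fields. Theorem \ref{A} needs no free field realization, and it applies to every $\g$, $k$ and $U$.

Unitary modules over $\cC_\kappa(U)$ come from the simply connected complex group $G$ with Lie algebra $\g$, regarded as a real Lie group. Let $K$ be its maximal compact subgroup.

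\begin{theorem}\label{B}
Let $U$, $\kappa$ be as in Theorem \ref{A}. Let $M$ be a unitary $U$-module, and let $X$ be an irreducible Hermitian Harish-Chandra module of $G$ with real infinitesimal character. There is a positive energy $\cC_\kappa(U)$-module $\cT(X,M)$ with a non-degenerate invariant Hermitian form which, up to a shift of degrees, is isomorphic to $(X\otimes M)^K$ as a graded Hermitian space. If $\cT(X,M)\neq0$, this form is definite if and only if $X$ is unitary.
\end{theorem}

For principal $W$-algebras we show that complex groups account for \emph{all} the unitary modules. Let $\g$ be simply laced, with root system $\Delta$ and Weyl group $W$. Write a central charge in the range \eqref{range} as $c=\ell+48\|\rho\|^2\cos^2\vartheta$ with $0<\vartheta<\frac\pi2$. The irreducible positive energy modules are labelled by $\lambda\in\h/W$. We write
\begin{equation}\label{param}
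\lambda=2\cos\vartheta\;\nu+\ii\,\sin\vartheta\;\mu,\qquad \mu,\nu\in\h_\R,
\end{equation}
and denote the module by $L(\mu,\nu)$; the vacuum module is $L(0,\rho)$. Put
\[
\Delta_\mu=\{\gamma\in\Delta\mid(\mu|\gamma)\in\Z\},\qquad
\g_\mu=\h\oplus\bigoplus_{\gamma\in\Delta_\mu}\g_\gamma .
\]
Let $G_\mu$ be the simply connected complex Lie group with Lie algebra $\g_\mu$, and let $X(\mu,\nu)$ be its irreducible Harish-Chandra module with Zhelobenko parameters $\nu\pm\mu/2$ (see \S\ref{sub:cx}).

\begin{theorem}\label{C}
Let $\g$ be simply laced and $\ell<c<m_0$. The module $L(\mu,\nu)$ over the principal $W$-algebra of central charge $c$ is unitary if and only if the representation $X(\mu,\nu)$ of $G_\mu$ is unitary.
\end{theorem}

In particular, in the coordinates \eqref{param} the unitary dual of the $W$-algebra does not depend on $c$. Its part with $\mu$ in the weight lattice is exactly the unitary dual of $G$ at real infinitesimal character. Theorem \ref{sigthm} gives the full signature of $L(\mu,\nu)$.

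For $sl_2$, Theorem \ref{C} matches the Virasoro modules with $0<h<\frac{c-1}{24}$ with the complementary series of $SL_2(\C)$. The case of $sl_3$ was settled in \cite{CTW}, and necessary conditions for $sl_n$ appear in \cite{ACHMP}. In types $A$ and $D$ the answer is made explicit by \cite{V}, \cite{B}, \cite{WZ}. In type $E$ we obtain an equivalence of two classification problems, not a list; the unitarity of each given module is then decided by the algorithm of \cite{ALTV}. We do not treat $c\ge m_0$.

Theorems \ref{A} and \ref{B} are consequences of a no-ghost theorem for an arbitrary real semisimple Lie algebra (Theorem \ref{noghost}). Its method, a vanishing theorem followed by a comparison of Euler characteristic and signature, is that of Frenkel, Garland and Zuckerman \cite{FGZ}. The BRST description of cosets is well known, see \cite{HR}, \cite{CLNS}, and so is the fact that cosets deform orbifolds \cite{CL}. Unitarity of non-compact cosets was studied for $SL_2(\R)/U(1)$ in \cite{DPL}, and for Hermitian symmetric spaces in \cite{BN}, \cite{BH}; the last paper also compares characters with signatures. To our knowledge, the use of complex groups at non-real levels is new.

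The proof of Theorem \ref{C} is independent of the no-ghost theorem. We show that the Liouville reflection operators of \cite{ZZ}, \cite{MO} tend, as $c\to\ell$, to the intertwining operators of complex groups, and that no signature changes along the way. A comparison of a similar kind, between complex groups and their quantum analogues, is due to Arano \cite{Ar}.

Section \ref{sec:back} collects the background. The no-ghost theorem is proved in Section \ref{sec:ng}, Theorems \ref{A} and \ref{B} in Section \ref{sec:AB}, and Theorem \ref{C} in Section \ref{sec:W}. Section \ref{sec:ex} contains examples and open questions.

\section{Notation and background}\label{sec:back}

\subsection{Invariant Hermitian forms}
We use the conventions of \cite[\S2]{KMP}. A conformal vertex algebra is $V=\bigoplus_{n\in\frac12\Z_+}V_n$ with $\dim V_n<\infty$ and $V_0=\C\one$. Let $\phi$ be a conjugate linear involution fixing the conformal vector $L$. For $a$ of weight $\Delta_a$ and parity $p(a)$ put $g(a)=e^{-\pi\ii(\Delta_a+p(a)/2)}\phi(a)$. A Hermitian form on a $V$-module, or a sesquilinear pairing of two modules, is \emph{invariant} if the adjoint of $a_n$ is
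\begin{equation}\label{adj}
a_n^*=\sum_{j\ge0}\tfrac1{j!}\bigl(L_1^jg(a)\bigr)_{-n}.
\end{equation}
It suffices to check \eqref{adj} on strong generators, and tensor products of invariant forms are invariant \cite{KMP0}, \cite[\S4]{KMP}. If $V$ has a non-degenerate invariant form, it is simple. A \emph{unitary module} is a module with a positive definite invariant form which is a direct sum of finite-dimensional $L_0$-eigenspaces, with eigenvalues in $h+\frac12\Z_+$ for some $h$.

Invariant bilinear forms on simple Lie algebras are normalized by $(\alpha|\alpha)=2$ for long roots. We put $\varphi(q)=\prod_{n\ge1}(1-q^n)$ and $\varphi(q)^{-\ell}=\sum_N p_\ell(N)q^N$.

\subsection{Signatures}
Let $\fk$ be the complexification of the Lie algebra $\fk_\R$ of a compact group. A \emph{$\fk$-type} is a finite-dimensional irreducible unitary $\fk_\R$-module. A $\fk$-module is \emph{admissible} if it is a direct sum of $\fk$-types with finite multiplicities.

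Let $N=\bigoplus N_n$ be graded with admissible pieces, and put $\ch N=\sum[N_n]q^n$. Suppose that the $N_n$ carry non-degenerate $\fk_\R$-invariant Hermitian forms. Decompose $N_n=N_n^+\oplus N_n^-$ into a positive and a negative definite submodule, and put
\[
\sig N=\sum\bigl([N_n^+]-[N_n^-]\bigr)q^n .
\]
Both $\ch$ and $\sig$ are multiplicative on tensor products in which all factors but one have finite-dimensional pieces. We denote by $[\,\cdot\,]^\fk$ the coefficient of the trivial $\fk$-type. For a finite-dimensional module $E$ let $S_q(E)=\sum[S^nE]q^n$ and $\Lambda_q(E)=\sum[\Lambda^nE]q^n$. Then
\begin{equation}\label{koszul}
S_q(E)\,\Lambda_{-q}(E)=1 .
\end{equation}
We shall use that the signature of a continuous path of Hermitian matrices of constant rank is constant.

\subsection{The relative BRST complex}\label{sub:brst}
We recall the construction of \cite{FGZ}. Let $e_i$ be a basis of $\fk_\R$, with $[e_i,e_j]=\sum f_{ij}^le_l$. The ghosts are odd fields $\psi_i$, $\psi^i$, of weights $1$, $0$ and of degrees $-1$, $1$, with $[\psi_{i,m},\psi^j_n]=\delta_i^j\delta_{m,-n}$. Let $\Gamma$ be the vertex algebra generated by the $\psi_i$ and the $T\psi^i$. It is conformal of central charge $-2\dim\fk$. As a $\fk$-module it is the exterior algebra on the $\psi_{i,-n}$, $\psi^i_{-n}$ with $n\ge1$.

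Let $N$ be a positive energy module over the affine algebra $\widehat\fk$, of level minus the Killing form $\mathrm{Kil}_\fk$. The operator
\begin{equation}\label{d}
d=\sum e_{i,n}\psi^i_{-n}-\tfrac12\sum f_{ij}^l:\psi^i_{-m}\psi^j_{-n}\psi_{l,m+n}:
\end{equation}
is a differential on $C(N)=(N\otimes\Gamma)^\fk$. The terms containing a zero mode of a ghost can be omitted, since their sum vanishes on $C(N)$. We write $H^\bullet(N)$ for the cohomology.

Suppose that $V$ is a conformal vertex algebra on which $\widehat\fk$ acts at this level through primary vectors of weight one. Then $C(V)$ is a vertex algebra, $d$ is an odd derivation, and the total conformal vector is a cocycle. Hence $H^0(V)$ is a conformal vertex algebra, and it acts on $H^0(N)$ for every $V$-module $N$.

\subsection{Representations of complex groups}\label{sub:cx}
Let $\fl$ be a reductive Lie algebra with Cartan subalgebra $\h$ and Weyl group $W_\fl$, all of whose roots have square length $2$. We regard its simply connected complex Lie group as a real group, and let $K$ be the subgroup corresponding to a compact form of $\fl$.

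Let $\mu,\nu\in\h_\R$, with $\mu$ integral on the roots of $\fl$. Let $I(\mu,\nu)$ be the principal series with Zhelobenko parameters
\[
\lambda_1=\nu+\mu/2,\qquad\lambda_2=\nu-\mu/2 .
\]
We fix the sign of $\mu$ by the rule $(I(\mu,\nu)\otimes E)^K=E_\mu$, where $E$ is a $K$-type and $E_\mu$ is its $\mu$-weight space. Let $X(\mu,\nu)$ be the irreducible subquotient containing the lowest $K$-type. The trivial representation is $X(0,\rho_\fl)$.

For a root $\gamma$ of $\fl$ put $m=(\mu|\gamma)$ and $y=(\nu|\gamma)$, and assume $y\ge0$. Let $J^0_\gamma$ be the operator on $E_\mu$ which acts on the vectors of spin $j$ for the $sl_2$-subalgebra of $\gamma$ by the scalar
\begin{equation}\label{scalar}
\prod_{l=|m|/2+1}^{j}\frac{y-l}{y+l},
\end{equation}
where $l$ increases in steps of $1$. We need three classical facts. For the first two see \cite{D}, \cite{B} and \cite[Ch.~XVI]{Kn}; for the third see \cite{BG} and \cite[Kap.~6]{J}.

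\smallskip
\noindent\textbf{(Z1)} The $X(\mu,\nu)$, with $(\mu,\nu)$ taken modulo $W_\fl$, are the irreducible Harish-Chandra modules with real infinitesimal character. The module $X(\mu,\nu)$ is Hermitian if and only if there is $w\in W_\fl$ with
\begin{equation}\label{herm}
w\mu=\mu,\qquad w\nu=-\nu .
\end{equation}

\noindent\textbf{(Z2)} Let $\nu$ be dominant and let $w$ satisfy \eqref{herm}. Take a reduced expression $w=s_{i_p}\cdots s_{i_1}$ and put $\gamma_a=s_{i_1}\cdots s_{i_{a-1}}\alpha_{i_a}$. Then the operators
\[
n_w\,J^0_{\gamma_p}\cdots J^0_{\gamma_1}\ :\ E_\mu\to E_\mu
\]
define an invariant Hermitian form on $I(\mu,\nu)$, and the quotient by its radical is $X(\mu,\nu)$. Here $n_w$ is a representative of $w$ in $K$, multiplied by the scalar which makes it the identity on $E_\mu$ for the $K$-type $E$ of extremal weight $\mu$.

\smallskip
\noindent\textbf{(Z3)} Assume that
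\begin{equation}\label{normal}
\lambda_1\text{ is dominant, and }(\lambda_2|\gamma)\le0\text{ for all }\gamma>0\text{ with }(\lambda_1|\gamma)=0 .
\end{equation}
Let $Z(\eta)$ be the Verma module over $\fl$ of highest weight $\eta-\rho_\fl$, and write the class of the simple quotient of $Z(\lambda_2)$ as $\sum_\eta c_\eta[Z(\eta)]$. Then $[X(\mu,\nu)]$ is the combination, with the same coefficients $c_\eta$, of the principal series with Zhelobenko parameters $(\lambda_1,\eta)$. In particular
\[
\dim\bigl(X(\mu,\nu)\otimes E\bigr)^K=\sum_\eta c_\eta\dim E_{\lambda_1-\eta}.
\]

\section{A no-ghost theorem}\label{sec:ng}

Let $\fa_\R=\fk_\R\oplus\fp_\R$ be a real semisimple Lie algebra with a Cartan decomposition. Let $\fa=\bigoplus_j\fa_j$ be the decomposition of its complexification into simple ideals, and let $a\mapsto\ov a$ be the conjugation. Choose numbers
\[
\kappa_j\in\C\setminus[0,\infty),\qquad\text{with }\kappa_{j'}=\ov{\kappa_j}\text{ whenever }\fa_{j'}=\ov{\fa_j}.
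\]
The level $B=\sum_j(\kappa_j-h_j^\vee)(\cdot|\cdot)_j$ is real on $\fa_\R$. So the conjugation extends to an involution $\phi$ of the affine vertex algebra $V^B(\fa)$, which fixes the Sugawara vector. For this involution, \eqref{adj} reads $a_n^*=-\ov a_{-n}$.

Let $U$ be a unitary conformal vertex algebra with a homomorphism $V^{B'}(\fk)\to U$ that sends $\fk_\R$ to $\phi$-fixed vectors of $U_1$. We assume that
\begin{equation}\label{anomaly}
B|_\fk+B'=-\mathrm{Kil}_\fk .
\end{equation}

Let $X$ be an irreducible $\fa$-module which is admissible over $\fk$ and has a non-degenerate $\fa_\R$-invariant Hermitian form. Let $\chi_j$ be its infinitesimal character with respect to $\fa_j$.

\begin{definition}
We call $X$ \emph{non-resonant} if for each $j$ one of the following holds:
\begin{enumerate}
\item $\fa_j$ acts trivially on $X$;
\item $\kappa_j\notin\R$ and $\chi_j$ is real;
\item $\kappa_j<0$ and $|\re(\chi_j|\alpha)|\le|\kappa_j|$ for all roots $\alpha$ of $\fa_j$.
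\end{enumerate}
\end{definition}

Let $\widehat X=U(\widehat\fa_-)\otimes X$ be the $V^B(\fa)$-module induced from $X$, where $\widehat\fa_\pm$ is spanned by the $a_n$ with $\pm n>0$. Let $h_X$ be the eigenvalue of $L_0$ on $X$. The form on $X$ extends uniquely to an invariant Hermitian form on $\widehat X$. Put
\[
\Pi=\prod_{n\ge1}S_{q^n}(\fp)\,\Lambda_{-q^n}(\fk).
\]

\begin{theorem}\label{noghost}
{\rm(a)} The conformal vertex algebra $\cC=H^0(V^B(\fa)\otimes U)$ is simple and unitary. Its central charge is $c_U-2\dim\fk+\sum_j(1-h_j^\vee/\kappa_j)\dim\fa_j$.

{\rm(b)} Let $X$ be non-resonant and let $M$ be a unitary $U$-module. Then $H^p(\widehat X\otimes M)=0$ for $p\ne0$. The $\cC$-module $\cT(X,M)=H^0(\widehat X\otimes M)$ has a non-degenerate invariant Hermitian form, and
\begin{equation}\label{chsig}
\begin{aligned}
\ch\cT(X,M)&=q^{h_X}\bigl[\ch X\cdot\ch M\cdot\Pi\bigr]^\fk,\\
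\sig\cT(X,M)&=q^{h_X}\bigl[\sig X\cdot\ch M\cdot\Pi\bigr]^\fk .
\end{aligned}
\end{equation}
In particular, $\cT(X,M)$ is unitary if $X$ is.
\end{theorem}

We first determine the signature of $\widehat X$.

\begin{lemma}\label{induced}
If $X$ is non-resonant, then the form on $\widehat X$ is non-degenerate and
\[
\sig\widehat X=q^{h_X}\sig X\cdot\prod_{n\ge1}S_{-q^n}(\fk)\,S_{q^n}(\fp).
\]
\end{lemma}

\begin{proof}
The radical is a graded submodule which meets $X$ trivially. Suppose it is non-zero. Then $\widehat X$ has a non-zero vector $v$ of positive depth which is killed by $\widehat\fa_+$. We may take $v$ homogeneous for the depth in each $\widehat\fa_j$. Fix $j$ for which this depth $n$ is positive.

Let $\Omega_j$ be the Casimir element of $\fa_j$. The Sugawara operator $L_0$ of $\fa_j$ acts on both $v$ and $X$ as $\Omega_j/2\kappa_j$. Hence
\begin{equation}\label{casimir}
\Omega_jv=\bigl(\Omega_j|_X+2n\kappa_j\bigr)v .
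\end{equation}
In case (1), $v$ lies in a finite-dimensional $\fa_j$-module, where the eigenvalues of $\Omega_j$ are non-negative. So $\kappa_j\ge0$, which is excluded.

In general $v$ lies in the tensor product of $X$ with a finite-dimensional $\fa_j$-module whose weights are sums of at most $n$ roots. By Kostant's theorem \cite{Ko}, the generalized infinitesimal characters of such a product have the form $\chi_j+\beta$, with $\beta$ one of these weights. So \eqref{casimir} gives
\[
2(\chi_j|\beta)+\|\beta\|^2=2n\kappa_j ,
\]
and in particular $\beta\ne0$. In case (2) the left side is real and the right side is not. In case (3) the real part of the left side is at least $-2n|\kappa_j|+\|\beta\|^2>2n\kappa_j$. This proves non-degeneracy.

Now replace every $\kappa_j$ by $\tau\kappa_j$, with $\tau\ge1$. Then $X$ remains non-resonant. Identify $S(\widehat\fa_-)\otimes X$ with the induced module by symmetrization, multiplied by $\tau^{-r/2}$ on $S^r(\widehat\fa_-)$. This map is $\fk$-equivariant. On each isotypic component of given depth we get a continuous family of non-degenerate forms on a finite-dimensional space. So the signature does not depend on $\tau$.

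Consider the scalar product of two monomials of lengths $r$ and $r'$. When it is computed with the commutation relations, each central term is $O(\tau)$ and uses up at least two of the $r+r'$ factors. So only the complete pairings of the factors survive as $\tau\to\infty$. The limit is the tensor product of the form on $X$ with the Fock form on $S(\widehat\fa_-)$ defined by
\[
(a_{-n},a'_{-n})=-n\sum_j\kappa_j(\ov a|a')_j .
\]
If $\ov{\fa_j}=\fa_j$, then $\kappa_j<0$, and this form is negative definite on $\fk\cap\fa_j$ and positive definite on $\fp\cap\fa_j$. If $\ov{\fa_j}\ne\fa_j$, these two ideals are isotropic and dual to each other. So the positive and the negative part of $\fa_j\oplus\ov{\fa_j}$ are both isomorphic to $\fa_j$ as $\fk$-modules, and so are its intersections with $\fp$ and with $\fk$.

Thus for every $n$ the positive part is isomorphic to $\fp$ and the negative part to $\fk$. The limit form is non-degenerate and has the stated signature.
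\end{proof}

\begin{proof}[Proof of Theorem \ref{noghost}]
Put $N=\widehat X\otimes M$. The $L_0$-eigenspaces of $C(N)$ are finite-dimensional, because $X$ is admissible.

\emph{The form.} Let $\phi$ fix the generators $\psi_i$, $T\psi^i$ of $\Gamma$. By \eqref{adj}, the invariant form on $\Gamma$ is the Fock form with
\[
\psi_{i,n}^*=\ii\,\psi_{i,-n},\qquad(\psi^i_n)^*=-\ii\,\psi^i_{-n}\qquad(n\neq0).
\]
For each $n\ge1$ the vectors $\psi_{i,-n}\one$ and $\psi^i_{-n}\one$ span two dual isotropic copies of $\fk$. Hence
\begin{equation}\label{ghostsig}
\sig\Gamma=\prod_{n\ge1}\Lambda_{q^n}(\fk)\,\Lambda_{-q^n}(\fk),\qquad
\sum_p(-1)^p\ch\Gamma^p=\prod_{n\ge1}\Lambda_{-q^n}(\fk)^2 .
\end{equation}
The tensor product form restricts to a non-degenerate form on $C(N)$, which pairs the degrees $p$ and $-p$. We have $e_{i,n}^*=-e_{i,-n}$, and the $f_{ij}^l$ are real. So \eqref{d} gives $d^*=\ii\,d$. It follows that $\operatorname{Im}d$ is isotropic, with orthogonal complement $\operatorname{Ker}d$. Therefore $H^\bullet(N)$ inherits a non-degenerate form, $H^p(N)$ is dual to $H^{-p}(N)$, and
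\begin{equation}\label{sigH}
\sig H^\bullet(N)=\sig C(N).
\end{equation}
The involution $\phi$ of $C(V^B(\fa)\otimes U)$ commutes with $d$, and so does $L_1$. So $\phi$ descends to $\cC$, and the identity \eqref{adj} descends to $H^0(N)$.

\emph{Vanishing.} Filter $C(N)$ by the part of the conformal weight carried by the factors $\psi^i_{-n}$. No term of $d$ lowers it. The terms which preserve it are the $e_{i,-n}\psi^i_n$ with $n>0$, and the cubic terms in which $m$ and $n$ have the same sign. They form the sum of two Chevalley--Eilenberg differentials, that of the homology of $\widehat\fk_-$ with coefficients in $N$ and that of the cohomology of $\widehat\fk_+$ with trivial coefficients. So the cohomology of the associated graded complex is
\[
\bigl(H_\bullet(\widehat\fk_-,N)\otimes H^\bullet(\widehat\fk_+,\C)\bigr)^\fk,
\]
where $H_i\otimes H^j$ has degree $j-i$. By the PBW theorem $\widehat X$ is free over $U(\widehat\fk_-)$, and hence so is $N$. Thus $H_i=0$ for $i>0$. The filtration is finite on each $L_0$-eigenspace, so $H^p(N)=0$ for $p<0$. By duality the same holds for $p>0$.

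\emph{Counting.} By the vanishing, $\ch H^0(N)$ is the Euler characteristic of $C(N)$. By \eqref{ghostsig} it equals
\[
q^{h_X}\Bigl[\ch X\cdot\ch M\cdot\prod_nS_{q^n}(\fp)\,S_{q^n}(\fk)\,\Lambda_{-q^n}(\fk)^2\Bigr]^\fk .
\]
By \eqref{sigH}, \eqref{ghostsig} and Lemma \ref{induced}, $\sig H^0(N)$ equals
\[
q^{h_X}\Bigl[\sig X\cdot\ch M\cdot\prod_nS_{q^n}(\fp)\,S_{-q^n}(\fk)\,\Lambda_{q^n}(\fk)\,\Lambda_{-q^n}(\fk)\Bigr]^\fk .
\]
Both products are equal to $\Pi$ by \eqref{koszul}. This proves \eqref{chsig}. If the form on $X$ is positive definite, the two series coincide, and so the form on $H^0(N)$ is positive definite.

Part (a) is the case $X=\C$, $M=U$. The central charge is the sum of those of $V^B(\fa)$, $U$ and $\Gamma$.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}\label{sec:AB}

We take for $\fa_\R$ the simple Lie algebra $\g$, regarded as a real Lie algebra. Then $\fa=\g\oplus\g$, the conjugation exchanges the two summands, and $\fk\cong\g$ is the diagonal. Put $\kappa_1=\kappa$ and $\kappa_2=\ov\kappa$. Condition \eqref{anomaly} reads
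\[
(\kappa-h^\vee)+(\ov\kappa-h^\vee)+k=-2h^\vee,
\]
which is the condition $\re\kappa=-k/2$. Since $\fp\cong\fk$ as $\fk$-modules, \eqref{koszul} gives $\Pi=1$.

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{noghost},
\[
\cC=H^0\bigl(V^{\kappa-h^\vee}(\g)\otimes V^{\ov\kappa-h^\vee}(\g)\otimes U\bigr)
\]
is simple and unitary, and has the graded dimension of $U^\g$. Its central charge is $c_U-h^\vee\dim\g\,(1/\kappa+1/\ov\kappa)$, which is \eqref{cc}. It remains to identify $\cC$ with the coset.

Let $N=V^{\kappa-h^\vee}(\g)\otimes U$, with the diagonal action of $\widehat\g$. The shifted level $\kappa+k$ is not real. So the lowest Sugawara weights of two Weyl modules never differ by a non-zero real number, and $N$ is a direct sum of irreducible Weyl modules. Hence
\begin{equation}\label{split}
N=\cC_\kappa(U)\oplus(\g N+\widehat\g_-N).
\end{equation}
Since $N/\widehat\g_-N\cong U$ as graded $\g$-modules, $\cC_\kappa(U)$ has the graded dimension of $U^\g$.

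Both factors of $N$ are simple, so its invariant bilinear form is non-degenerate. The decomposition \eqref{split} is orthogonal for this form. Hence the form is non-degenerate on $\cC_\kappa(U)$, which is therefore simple.

The inclusion of $N$ into $N\otimes V^{\ov\kappa-h^\vee}(\g)\otimes\Gamma$ maps $\cC_\kappa(U)$ to cocycles of degree $0$. We obtain a homomorphism $\cC_\kappa(U)\to\cC$ which commutes with $L_n$ for $n\ge-1$. It is injective by simplicity, and bijective by comparison of graded dimensions. The difference of the two conformal vectors is then a central vector of weight $2$ in a simple vertex algebra, so it is zero.
\end{proof}

\begin{lemma}\label{alltypes}
Let $\mathfrak s$ be a semisimple Lie algebra, and let $M$ be a unitary positive energy $\widehat{\mathfrak s}$-module with finite-dimensional graded pieces and positive level on each simple ideal. If a simple $\mathfrak s$-module $E$ occurs in $M$, then so does every finite-dimensional simple $\mathfrak s$-module whose weights are congruent to those of $E$ modulo the root lattice.
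\end{lemma}

\begin{proof}
Take $E$ inside a graded piece of $M$, and consider the $\mathfrak s$-map $\mathfrak s\otimes E\to M$, $a\otimes e\mapsto a_{-n}e$. For large $n$ all $a_n$ kill $E$. So the form of $M$ pulls back to $n$ times a positive definite form plus a form independent of $n$. Hence the map is injective for large $n$, and by iteration all constituents of $\mathfrak s^{\otimes r}\otimes E$ occur in $M$.

Every simple module of the adjoint group occurs in some $\mathfrak s^{\otimes r}$. If $E'$ is as in the statement, then $E'\otimes E^*$ is a module of the adjoint group, and $E'\subseteq(E'\otimes E^*)\otimes E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The module $X$ is non-resonant by condition (2). Since $\Pi=1$, formulas \eqref{chsig} say that $\cT(X,M)$ and $(X\otimes M)^K$ have the same dimension and signature in each degree, after a shift by $h_X$.

Suppose that this space is non-zero. The weights of the irreducible module $X$ lie in one coset of the root lattice. By Lemma \ref{alltypes}, the dual of every $K$-type of $X$ occurs in $M$. So the form on $(X\otimes M)^K$ is definite exactly when the form on $X$ is.
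\end{proof}

\section{Unitary modules over principal $W$-algebras}\label{sec:W}

In this section $\g$ is simply laced of rank $\ell$. For $0<\vartheta<\frac\pi2$ put
\[
b=e^{\ii\vartheta},\qquad Q=b+\ov b,\qquad t=-b^2 ,
\]
and let $\cW$ be the principal $W$-algebra of level $t-h^\vee$. Its central charge is $\ell+12Q^2\|\rho\|^2$. In the notation of \eqref{param} and \S\ref{sub:cx},
\[
\lambda=Q\nu+\ii\,\sin\vartheta\;\mu=b\lambda_1+\ov b\lambda_2 .
\]

\subsection{Fock modules and reflection operators}
We compose the free field realization of \cite[\S4]{KMP} with the rescaling $u\mapsto-bu$ of $\h$. This embeds $\cW$ in the Heisenberg vertex algebra with
\[
[u_m,v_n]=-m(u|v)\delta_{m,-n},\qquad L=-\tfrac12\sum_i:u^iu^i:-\,Q\,T\rho ,
\]
where $u^i$ is an orthonormal basis of $\h_\R$. The involution of \cite[Lemmas 4.2, 4.3]{KMP}, which defines the unitary structure of $\cW$, becomes conjugation with respect to $\h_\R$.

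Let $\cF=\bigoplus_N\cF_N$ be the Fock space of the modes $u_{-n}$, $n\ge1$, with vacuum vector $v_0$. It has a positive definite form with $u_n^*=-u_{-n}$ for $u\in\h_\R$ and $n\ne0$. Each $w\in W$ acts on $\cF$ by a unitary operator $\sigma_w$. Let $F_\lambda$ be the $\cW$-module $\cF$ on which $u_0$ acts by $(u|Q\rho+\lambda)$. Its lowest weight is
\[
h(\lambda)=\tfrac12\bigl(Q^2\|\rho\|^2-(\lambda|\lambda)\bigr).
\]
For $u\in\h_\R$, formula \eqref{adj} reads $u_n^*=-u_{-n}+2Q(u|\rho)\delta_{n,0}$. So the form on $\cF$ is an invariant pairing between $F_{-\ov\lambda}$ and $F_\lambda$.

For a root $\gamma$ put $L^\gamma=-\frac14:\gamma\gamma:-\frac Q2T\gamma$. We use the following standard facts; see \cite[Ch.~15]{FB}, \cite{A}, \cite{ACL}.
\begin{itemize}
\item[(F1)] $\cW$ contains vectors $a^1,\dots,a^\ell$, where $a^i$ is a basic invariant $P_i\in S(\h)^W$ plus terms of the same weight which involve derivatives.
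\item[(F2)] For each simple root $\alpha$, $\cW$ lies in the subalgebra $\cV_\alpha$ generated by $L^\alpha$ and $\alpha^\perp$.
\item[(F3)] The irreducible positive energy $\cW$-modules are parametrized by $\lambda\in\h/W$. The module $L(\mu,\nu)$ attached to $\lambda$ is the simple quotient of the submodule of $F_\lambda$ generated by $v_0$.
\end{itemize}
By (F3), $L(\mu,\nu)$ has a non-zero invariant Hermitian form only if $-\ov\lambda\in W\lambda$. This means that \eqref{herm} holds for some $w\in W$.

Let $\cF^\gamma$ be the tensor factor of $\cF$ generated by the $\gamma_{-n}$. Let $\cF^\gamma(x)$ be the $L^\gamma$-module $\cF^\gamma$ on which $\gamma_0$ acts by $Q+x$. Its central charge is $1+6Q^2$ and its lowest weight is $(Q^2-x^2)/4$. Let $\iota_x$ be the canonical map from the Virasoro Verma module to $\cF^\gamma(x)$. Its matrix entries are polynomials in $x$ and $Q$. Up to a non-zero constant, its determinant in degree $N$ is \cite[Ch.~8]{IK}
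\begin{equation}\label{det}
\prod_{r,s\ge1}(x+rb+s\ov b)^{p_1(N-rs)} .
\end{equation}
It does not vanish for $\re x\ge0$. For such $x$ we have the reflection operator
\[
R_\gamma(x)=\iota_{-x}\iota_x^{-1}:\ \cF^\gamma(x)\to\cF^\gamma(-x),
\]
and we put $J_\gamma(x)=\sigma_{s_\gamma}R_\gamma(x)$. Both act on $\cF$ through the factor $\cF^\gamma$. If $\alpha$ is simple, then by (F2) $R_\alpha((\lambda|\alpha))$ is a homomorphism of $\cW$-modules $F_\lambda\to F_{s_\alpha\lambda}$ which fixes $v_0$.

\begin{lemma}\label{cyclic}
If $\nu$ is dominant, then $F_\lambda$ is generated by $v_0$.
\end{lemma}

\begin{proof}
Apply to $v_0$ the ordered monomials of degree $N$ in the $a^i_{-n}$, $n\ge1$. Let $D_N(\lambda)$ be the determinant of the resulting $p_\ell(N)$ vectors of $\cF_N$.

By (F1), the part of $a^i_{-n}$ of highest degree in $\lambda$ is $(\nabla P_i(\lambda))_{-n}$. The Jacobian of the $P_i$ is a multiple of $\prod_{\gamma>0}(\lambda|\gamma)$. So the leading term of $D_N$ is a non-zero multiple of $\prod_{\gamma>0}(\lambda|\gamma)^{e_N}$, where $\ell e_N$ is the total number of factors in all the monomials. Thus $e_N=\sum_{r,s\ge1}p_\ell(N-rs)$. This is also the degree of
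\[
d_N(x)=\prod_{r,s\ge1}(x+rb+s\ov b)^{p_\ell(N-rs)} .
\]

Let $\alpha$ be a simple root. By (F2), our vectors are the images of vectors in the Verma module of $\cV_\alpha$, whose coordinates are $s_\alpha$-invariant polynomials in $\lambda$. So by \eqref{det}, $D_N$ is the product of $d_N((\lambda|\alpha))$ and an $s_\alpha$-invariant polynomial.

Suppose that $d_N((\lambda|\gamma))$ divides $D_N$ for a positive root $\gamma\neq\alpha$. Then it divides the invariant factor, and so does $d_N((\lambda|s_\alpha\gamma))$. By induction on the height, $d_N((\lambda|\gamma))$ divides $D_N$ for all $\gamma>0$. Comparing degrees, we see that $D_N$ is a non-zero multiple of $\prod_{\gamma>0}d_N((\lambda|\gamma))$. If $\nu$ is dominant, every linear factor has positive real part.
\end{proof}

Now fix $\mu$, a dominant $\nu$, and $w\in W$ satisfying \eqref{herm}. Take a reduced expression of $w$ in $W$, and let $\gamma_1,\dots,\gamma_p$ be the associated positive roots, as in (Z2). The composite of the reflection operators along this expression is the homomorphism
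\begin{equation}\label{Aop}
A(\vartheta)=\sigma_w\,J_{\gamma_p}((\lambda|\gamma_p))\cdots J_{\gamma_1}((\lambda|\gamma_1))\ :\ F_\lambda\to F_{w\lambda}=F_{-\ov\lambda}.
\end{equation}
As an operator on each $\cF_N$ it depends continuously on $\vartheta\in(0,\frac\pi2)$.

\begin{proposition}\label{form}
The formula $(v,A(\vartheta)v')$ defines an invariant Hermitian form on $F_\lambda$. The quotient by its radical is $L(\mu,\nu)$.
\end{proposition}

\begin{proof}
Both $A(\vartheta)$ and its adjoint are homomorphisms $F_\lambda\to F_{-\ov\lambda}$ fixing $v_0$. They coincide by Lemma \ref{cyclic}. A submodule of $F_{-\ov\lambda}$ which does not contain $v_0$ is orthogonal to $v_0$, hence to all of $F_\lambda$, so it is zero. Thus the image of $A(\vartheta)$ is generated by $v_0$, and each of its non-zero submodules contains $v_0$. So the image is irreducible.
\end{proof}

\subsection{The limit $c\to\ell$}
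At $\vartheta=\frac\pi2$ we have $Q=0$ and $\lambda=\ii\,\mu$. With respect to the operators $-\ii\,u_n$, the space $F_\lambda$ is then the usual unitary Fock module $\pi_\mu$ of level $1$ and weight $\mu$.

By the Frenkel--Kac construction \cite{FK}, the space
\[
M^\mu=\bigoplus_{\beta\in\Z\Delta_\mu}\pi_{\mu+\beta}
\]
is a unitary $\widehat\g_\mu$-module of level $1$. Write $M^\mu=\bigoplus_EE\otimes M_E$, where $E$ runs over the $K$-types of $G_\mu$ and the $M_E$ are graded Hilbert spaces. Then
\begin{equation}\label{FKdec}
\pi_{\mu+\beta}=\bigoplus_EE_{\mu+\beta}\otimes M_E,\qquad
\ch\pi_{\mu+\beta}=q^{\|\mu+\beta\|^2/2}\varphi(q)^{-\ell}.
\end{equation}
In particular, for $\gamma\in\Delta_\mu$ the operator $J^0_\gamma$ of \S\ref{sub:cx} acts on $\cF=\pi_\mu$.

\begin{proposition}\label{limit}
Let $\gamma$ be a root with $(\nu|\gamma)\ge0$. As $\vartheta\to\frac\pi2$ with $\mu$ and $\nu$ fixed, $J_\gamma((\lambda|\gamma))$ tends to $J^0_\gamma$ if $\gamma\in\Delta_\mu$, and to the identity otherwise.
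\end{proposition}

\begin{proof}
Put $m=(\mu|\gamma)$, $y=(\nu|\gamma)$ and $x=Qy+\ii\,m\sin\vartheta$. We work in $\cF^\gamma$.

We first show that
\begin{equation}\label{contraction}
\|J_\gamma(x)\|\le1\qquad\text{for }\re x\ge0 .
\end{equation}
If $x$ is purely imaginary, then $\cF^\gamma(\pm x)$ are unitary Virasoro modules generated by $v_0$, so $R_\gamma(x)$ is unitary. In each degree, $R_\gamma(x)$ is a rational function of $x$ without poles in $\re x\ge0$. It is bounded on the imaginary axis, hence also at infinity. So \eqref{contraction} follows from the maximum principle.

It is therefore enough to identify an arbitrary limit point $J$ of $J_\gamma(x)$, limits being taken in each degree. For $Q=0$, the operator $\sigma_{s_\gamma}$ is an isomorphism $\cF^\gamma(-x)\to\cF^\gamma(x)$. So $J$ is an endomorphism, fixing $v_0$, of the Fock module of central charge $1$ and lowest weight $m^2/4$.

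If $m\notin\Z$, this module is irreducible, and $J=1$.

Let $m\in\Z$. The module is then the direct sum of the irreducible modules of lowest weights $j^2$, $j\in|m|/2+\Z_+$, each occurring once. The $j$-th summand consists of the vectors of spin $j$ for the $sl_2$-subalgebra of $\gamma$ \cite{S}. Its dimension in degree $N$ is
\[
p_1(N-N_j)-p_1(N-N_{j+1}),\qquad\text{where }N_j=j^2-m^2/4 .
\]
So $J$ acts on the $j$-th summand by a scalar $z_j$. We find the $z_j$ from determinants.

In degree $N$ the determinant of $\sigma_{s_\gamma}$ is $(-1)^{\sum p_1(N-rs)}$, since the exponent is the total number of parts of the partitions of $N$. By \eqref{det}, the determinant of $J_\gamma(x)$ is therefore the product over $r,s\ge1$ of the $p_1(N-rs)$-th powers of
\[
\frac{x-rb-s\ov b}{x+sb+r\ov b}
=\frac{Q\bigl(y-\frac{r+s}2\bigr)+\ii\,(m-r+s)\sin\vartheta}{Q\bigl(y+\frac{r+s}2\bigr)+\ii\,(m-r+s)\sin\vartheta}.
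\]
If $r-s\ne m$, this ratio tends to $1$. If $r-s=m$, it equals $(y-l)/(y+l)$ with $l=(r+s)/2$, and then $rs=N_l$. Hence
\[
\det J|_{\cF^\gamma_N}=\prod_{l\in|m|/2+1+\Z_+}\Bigl(\frac{y-l}{y+l}\Bigr)^{p_1(N-N_l)} .
\]
The scalars \eqref{scalar} give the same determinants. If $y\notin\frac12\Z_{>0}$, none of them is zero. Since the $j$-th summand has dimension $1$ in degree $N_j$ and the later ones have dimension $0$, induction on $j$ shows that $z_j$ is given by \eqref{scalar}.

Finally, by \eqref{contraction} the functions $y\mapsto J_\gamma(x)$ are holomorphic and uniformly bounded on $\re y>0$. By Vitali's theorem, the convergence extends to the remaining values of $y$.
\end{proof}

\begin{proposition}\label{endpoint}
The limit $A(\frac\pi2)=\lim_{\vartheta\to\pi/2}A(\vartheta)$ exists. The quotient of $\cF$ by the radical of the form $(v,A(\frac\pi2)v')$ is isomorphic, as a graded Hermitian space, to
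\[
\bigoplus_E\bigl(X(\mu,\nu)\otimes E\bigr)^K\otimes M_E ,
\]
where $\cF_N$ is placed in degree $N+\|\mu\|^2/2$.
\end{proposition}

\begin{proof}
By \eqref{Aop} and Proposition \ref{limit}, the limit is $\sigma_w$ times the ordered product of the $J^0_{\gamma_a}$ with $\gamma_a\in\Delta_\mu$. We compare it with the operator in (Z2) for $\fl=\g_\mu$.

Since $w$ fixes $\mu$, it is a product of reflections in roots orthogonal to $\mu$. So it belongs to the Weyl group of $\g_\mu$. The hyperplanes $\gamma_a^\perp$ are the walls crossed, in order, by a minimal gallery from the dominant chamber $C$ to $w^{-1}C$. Each chamber of $\Delta$ lies in a unique chamber of $\Delta_\mu$. So the $\gamma_a\in\Delta_\mu$ give the walls of a gallery for $\Delta_\mu$, which is minimal because no wall is crossed twice. They are thus the roots attached to a reduced expression of $w$ in the Weyl group of $\g_\mu$.

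On $\pi_\mu$, both $\sigma_w$ and $n_w$ conjugate $u_n$ into $(wu)_n$, so they are proportional. The vector $v_0$ generates the $\g_\mu$-module of extremal weight $\mu$, so both operators fix it. Hence $\sigma_w=n_w$ on $\pi_\mu$. The statement now follows from (Z2) and \eqref{FKdec}.
\end{proof}

\subsection{Constancy of the rank}
We need two results on characters. Let $\Lambda$ be a weight of $\widehat\g$ of level $t-h^\vee$, with finite part $\ov\Lambda$. Write the class of the simple module of highest weight $\Lambda$ as $\sum c_{\Lambda'}[Z(\Lambda')]$, where now $Z(\Lambda')$ is the Verma module of highest weight $\Lambda'$.
\begin{itemize}
\item[(C1)] \cite{KT}, \cite{So}. The $c_{\Lambda'}$ are given by the Kazhdan--Lusztig formula for the integral Weyl group. They depend only on the system of positive integral roots and on the values of $\Lambda+\widehat\rho$ on their coroots. The same formula holds for finite-dimensional reductive Lie algebras.
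\item[(C2)] \cite[\S\S7.6, 7.7]{A}. Suppose that $(\ov\Lambda+\rho|\gamma)\notin\Z_{>0}$ for all $\gamma>0$. Then the irreducible $\cW$-module attached to $\lambda=\ov b(\ov\Lambda+\rho)$ has the character
\[
\varphi(q)^{-\ell}\sum c_{\Lambda'}\,q^{h(\ov b(\ov{\Lambda'}+\rho))}.
\]
\end{itemize}
The sign convention for $\lambda$ in (C2) is immaterial, since $\lambda$ and $-\lambda$ label contragredient modules.

\begin{proposition}\label{rank}
For every $N$, the rank of $A(\vartheta)$ on $\cF_N$ is the same for all $\vartheta\in(0,\frac\pi2]$.
\end{proposition}

\begin{proof}
By Propositions \ref{form} and \ref{endpoint}, we have to show that for $\vartheta<\frac\pi2$
\begin{equation}\label{charid}
q^{\|\mu\|^2/2-h(\lambda)}\ch L(\mu,\nu)=\sum_E\dim\bigl(X(\mu,\nu)\otimes E\bigr)^K\,\ch M_E .
\end{equation}
Neither side changes when $(\mu,\nu)$ is conjugated by $W$. So we may drop the assumption that $\nu$ is dominant, and assume instead that \eqref{normal} holds for all positive roots of $\g$. Let $c_\eta$ be the coefficients in (Z3) for $\fl=\g_\mu$. By (Z3) and \eqref{FKdec}, the right side of \eqref{charid} is
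\begin{equation}\label{rhs}
\varphi(q)^{-\ell}\sum_\eta c_\eta\,q^{\|\lambda_1-\eta\|^2/2}.
\end{equation}
The integral root system of $\lambda_2$ in $\g_\mu$ is
\[
\Delta'=\{\gamma\in\Delta\mid(\lambda_1|\gamma)\in\Z,\ (\lambda_2|\gamma)\in\Z\},
\]
and $\eta$ runs over the orbit of $\lambda_2$ under its Weyl group.

Define $\Lambda$ by $\ov\Lambda+\rho=b\lambda=\lambda_2-t\lambda_1$. For a real affine root $\gamma+n\delta$ we have
\[
(\Lambda+\widehat\rho\,|\,\gamma+n\delta)=(\lambda_2|\gamma)+t\bigl(n-(\lambda_1|\gamma)\bigr).
\]
Since $t\notin\R$, this is an integer if and only if $\gamma\in\Delta'$ and $n=(\lambda_1|\gamma)$. In that case it equals $(\lambda_2|\gamma)$. So $\gamma\mapsto\gamma+(\lambda_1|\gamma)\delta$ is an isomorphism of $\Delta'$ onto the integral root system of $\Lambda$, and it matches the values of $\lambda_2$ with those of $\Lambda+\widehat\rho$. It preserves positive roots, because $\lambda_1$ is dominant.

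The weight $\Lambda'$ which corresponds to $\eta$ satisfies $\ov{\Lambda'}+\rho=\eta-t\lambda_1$, and $c_{\Lambda'}=c_\eta$ by (C1). The hypothesis of (C2) follows from the second condition in \eqref{normal}. Therefore
\[
\ch L(\mu,\nu)=\varphi(q)^{-\ell}\sum_\eta c_\eta\,q^{h(b\lambda_1+\ov b\eta)}.
\]
Since $\|\eta\|=\|\lambda_2\|$, we have
\[
h(b\lambda_1+\ov b\eta)-h(\lambda)=(\lambda_1|\lambda_2-\eta)=\tfrac12\bigl(\|\lambda_1-\eta\|^2-\|\mu\|^2\bigr).
\]
So the left side of \eqref{charid} is also equal to \eqref{rhs}.
\end{proof}

The next result is a refinement of Theorem \ref{C}.

\begin{theorem}\label{sigthm}
Let $\ell<c<m_0$. The module $L(\mu,\nu)$ has a non-zero invariant Hermitian form if and only if $X(\mu,\nu)$ has one. In this case there is an isomorphism of graded Hermitian spaces
\[
L(\mu,\nu)\cong\bigl(X(\mu,\nu)\otimes M^\mu\bigr)^K ,
\]
up to a shift of degrees. Here the forms are normalized to be positive on $v_0$ and on the lowest $K$-type.
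\end{theorem}

\begin{proof}
An element of $W$ which fixes $\mu$ lies in the Weyl group of $\g_\mu$. So by (Z1), (F3) and Proposition \ref{form}, both modules are Hermitian exactly when \eqref{herm} has a solution.

In this case we may take $\nu$ dominant. On each $\cF_N$, the operators $A(\vartheta)$, $0<\vartheta\le\frac\pi2$, form a continuous path of Hermitian matrices. Its rank is constant by Proposition \ref{rank}, and hence so is its signature. Now apply Propositions \ref{form} and \ref{endpoint}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
On both irreducible modules an invariant Hermitian form is unique up to a real scalar. Apply Lemma \ref{alltypes} to $[\g_\mu,\g_\mu]$. It shows that every $K$-type $E$ with $E_\mu\ne0$ occurs in $M^\mu$, and these include the duals of all $K$-types of $X(\mu,\nu)$. So the form on $(X(\mu,\nu)\otimes M^\mu)^K$ is positive definite if and only if the form on $X(\mu,\nu)$ is. Theorem \ref{sigthm} completes the proof.
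\end{proof}

\section{Examples and open questions}\label{sec:ex}

\begin{remark}
Table \ref{tab} shows the central charges given by Theorem \ref{A} for some choices of $U$. The right end points are attained by the BRST algebra of Section \ref{sec:AB} at $\kappa=-k/2$, to which Theorem \ref{noghost}(a) still applies. The first two intervals are the ones obtained from non-real levels in \cite[\S\S4, 5]{KMP}, for the principal $W$-algebras of $\g$ and of $osp(1|2n)$.
\end{remark}

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
$\g$ & $U$ & left end point & length of the interval\\
\hline
simply laced & $V_1(\g)$ & $\ell$ & $48\|\rho\|^2$\\
$so_{2n+1}$ & $2n+1$ free fermions & $n+\frac12$ & $4n(4n^2-1)$\\
$sl_2$ & $V_k(sl_2)$ & $\frac{3k}{k+2}$ & $24/k$\\
$G_2$ & $V_1(G_2)$ & $\frac{14}5$ & $224$\\
$F_4$ & $V_1(F_4)$ & $\frac{26}5$ & $1872$\\
\hline
\end{tabular}
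\medskip
\caption{Central charges of the unitary vertex algebras $\cC_\kappa(U)$.}\label{tab}
\end{table}

\begin{remark}
Theorem \ref{noghost} gives unitary vertex algebras for every real form $\fa_\R$ of a simple Lie algebra. Indeed, if $\kappa$ is a sufficiently negative integer, the level $B'$ in \eqref{anomaly} is a positive integer on each simple ideal of $\fk$, and is positive on the centre. So $U$ can be taken to be a tensor product of integrable affine and Heisenberg vertex algebras.
\end{remark}

\begin{remark}
Let $\mu$ be in the weight lattice, and let $E$ be a $K$-type with $E_\mu\neq0$ and highest weight $\xi$. Then \cite[Exercise 12.17]{K}
\[
\ch M_E=q^{\|\xi\|^2/2}\varphi(q)^{-\ell}\prod_{\alpha>0}\bigl(1-q^{(\xi+\rho|\alpha)}\bigr).
\]
Let $\g$ be of type $D$ or $E$, with highest root $\theta$, and let $\omega$ be the fundamental weight of the branch node. The minimal representation $X(0,\rho-\omega)$ of $G$ is unitary. Its $K$-types have highest weights $n\theta$, $n\ge0$, and multiplicity one (see \cite{GS}). So $L(0,\rho-\omega)$ is unitary for all $c$ in the range \eqref{range}, with character
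\[
q^h\varphi(q)^{-\ell}\sum_{n\ge0}q^{n^2}\prod_{\alpha>0}\bigl(1-q^{(n\theta+\rho|\alpha)}\bigr),
\qquad h=\frac{c-\ell}{24}\Bigl(1-\frac{\|\rho-\omega\|^2}{\|\rho\|^2}\Bigr).
\]
For $E_8$ this is a unitary module with $h=(c-8)/62$ for every $c$ with $8<c<29768$.
\end{remark}

\begin{remark}
Two questions remain open.

(1) For $c\ge m_0$ the number $b$ is real, and all the hyperplanes $(\lambda|\gamma)=rb+s/b$ meet $\h_\R$. The proof of Proposition \ref{rank} uses $t\notin\R$, and we do not obtain the unitary dual in this range.

(2) Let $\g$ be simply laced, $U=V_1(\g)$, and let $\mu$ be in the weight lattice. By Theorems \ref{B} and \ref{sigthm}, $\cT(X(\mu,\nu),M^\mu)$ has the same graded dimension and signature as $L(\mu,\nu)$. We expect that $\cT(X,M)$ is irreducible or zero for all $U$ and all irreducible $M$, and that Theorem \ref{C} has an analogue for $\cC_\kappa(U)$ whenever $U$ is rational. Neither statement is proved here.
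\end{remark}

\end{document}
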